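\documentclass{amsart}

\usepackage{amssymb, amscd, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\WF}{\mathcal{W}_{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\RG}{R\mathbf{\Gamma}}
\newcommand{\Alg}{\mathrm{Alg}_{u}/F}
\newcommand{\PAlg}{\mathrm{PAlg}_{u}/F}
\newcommand{\IAlg}{\mathrm{IAlg}_{u}/F}
\newcommand{\IPAlg}{\mathrm{IPAlg}_{u}/F}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Spec}{Spec}
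\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sHom}{\mathbf{Hom}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}

\title[Duality for local rings of arbitrary dimension]
{Finiteness, duality and class field theory for local rings of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a complete noetherian local domain of mixed characteristic $(0,p)$ with perfect residue field. We show that the $p$-power torsion cohomology of its punctured spectrum is represented by ind-pro-unipotent groups with finitely many components, and that these groups satisfy Poincar\'e duality. The coefficients are Tate twists if $A$ has an isolated singularity, and arbitrary constructible sheaves on $\Spec A[1/p]$ in general. This extends theorems of Serre in dimension one and of Saito and Suzuki in dimension two to all dimensions. No resolution or alteration in mixed characteristic is used.
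\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

\subsection{Aim of the paper}

Let $A$ be a complete noetherian local domain of dimension $d$ and mixed characteristic $(0,p)$ whose residue field $F$ is perfect. Its punctured spectrum is the algebraic counterpart of the link of a singularity, so one expects a Poincar\'e duality in dimension $2d-1$. For coefficients prime to $p$, finiteness and duality are theorems of Gabber \cite{ILO14}. For $p$-power torsion coefficients the cohomology groups are infinite, and the expected statement is a duality of unipotent groups over $F$. For $d=1$ this is Serre's local class field theory \cite{Ser61} and B\'egueri's duality \cite{Beg80}. For $d=2$, Saito \cite{Sai86, Sai87} treats finite $F$. For general $F$, Suzuki constructs the group structures and a derived duality in \cite{Suz21}, and in \cite{Suz22} he proves the finiteness needed to pass to the individual groups.

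In this paper we prove the structure theorem and the duality theorem in every dimension. The arguments in dimension two depend on a resolution of $A$ with normal crossing special fiber and on calculations with symbols. Neither is available in general, and our method is different. The closest results in higher dimension that we know concern finite residue fields: Sato's duality for proper semistable schemes \cite{Sat07}, the class field theory of Kerz and Zhao for local rings of equal characteristic \cite{KZ19}, and Li's duality with $\Q_{p}$-coefficients for smooth rigid spaces \cite{Li24}.

\subsection{Main results}

Write $\Alg$ for the category of perfections of commutative unipotent algebraic groups over $F$, and $\PAlg$, $\IAlg$, $\IPAlg$ for its pro-, ind- and ind-pro-categories. We call their objects algebraic, pro-algebraic, and so on. The relevant finiteness condition is membership in Suzuki's class $\WF$ (\cite[Definition 1.1]{Suz22}). A group $G \in \IPAlg$ lies in $\WF$ if $\pi_{0}G$ is finite and $G^{0}$ is an extension $0 \to G' \to G^{0} \to G'' \to 0$, where $G'$ is the limit of a countable tower of connected algebraic groups along surjections with connected kernels, and $G''$ is a countable increasing union of connected algebraic groups. Connected groups in $\WF$ have Serre duals in $\WF$.

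Let $A$ be as above, with maximal ideal $\m$, and set $X = \Spec A \setminus \{\m\}$. Let $R$ run through the ind-rational $F$-algebras, that is, the filtered unions of finite products of perfect fields over $F$. Set
\[
A_{R} = \varprojlim_{k} W(R) \otimes_{W(F)} A/\m^{k}, \qquad X_{R} = X \times_{A} A_{R}.
\]
An object of $D^{b}(\IPAlg)$ is determined by its pro-\'etale cohomology as a functor in $R$ (\cite{Suz20}), and we identify it with this functor.

Let $\Z/p^{n}(r)$, for $n \ge 1$ and $r \in \Z$, be the syntomic complex of Bhatt and Lurie \cite{BL22}. It is $\mu_{p^{n}}^{\otimes r}$ where $p$ is invertible, and it extends the $p$-adic \'etale Tate twists of semistable schemes (\cite[Theorem 1.8]{BM23}). Let $\RG(X, \Z/p^{n}(r))$ be the functor $R \mapsto R\Gamma(X_{R}, \Z/p^{n}(r))$, and write $\bH^{q}$ for its cohomology sheaves.

\begin{Thm} \label{thm:structure}
Assume that $d \ge 2$ and $X$ is regular. Then $\RG(X, \Z/p^{n}(r))$ belongs to $D^{b}(\IPAlg)$. Its cohomology groups lie in $\WF$, vanish outside $0 \le q \le 2d-1$, and have the following types:
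\[
\begin{array}{c|ccc}
 & q \le r & r < q < r+d & r+d \le q \\ \hline
\bH^{q}(X, \Z/p^{n}(r)) & \text{pro-algebraic} & \text{algebraic} & \text{ind-algebraic}
\end{array}
\]
\end{Thm}

\begin{Thm} \label{thm:duality}
Under the same assumptions, the cup product gives a perfect pairing
\[
\RG(X, \Z/p^{n}(r)) \otimes^{L} \RG(X, \Z/p^{n}(d-r)) \to \Q_{p}/\Z_{p}[1-2d].
\]
It induces a Serre duality and a Pontryagin duality
\begin{align*}
\bH^{q}(X, \Z/p^{n}(r))^{0} &\leftrightarrow \bH^{2d-q}(X, \Z/p^{n}(d-r))^{0}, \\
\pi_{0}\bH^{q}(X, \Z/p^{n}(r)) &\leftrightarrow \pi_{0}\bH^{2d-1-q}(X, \Z/p^{n}(d-r)).
\end{align*}
\end{Thm}

For $d=2$ our groups are those of \cite{Suz21, Suz22}, since complexes with cohomology in $\WF$ are determined by their values on perfect fields (\cite[Proposition 3.1.5]{Suz21}). For every $d \ge 2$, the group $\bH^{2}(X, \Z/p^{n}(1))$, which combines the Picard and Brauer groups, is finite-dimensional. Its identity component is dual to that of $\bH^{2d-2}(X, \Z/p^{n}(d-1))$. When $d=2$, this is the self-duality underlying Picard--Brauer duality.

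After inverting $p$ we can allow arbitrary singularities and arbitrary coefficients. Let $j \colon \Spec A[1/p] \to X$ be the inclusion. For a bounded constructible complex $\cF$ of $\Z/p^{n}$-modules on $\Spec A[1/p]$, define
\[
\RG(A[1/p], \cF)(R) = R\Gamma(A_{R}[1/p], \cF), \qquad
\RG_{c}(A[1/p], \cF)(R) = R\Gamma(X_{R}, j_{!}\cF).
\]
Let $D\cF$ be the Verdier dual, with the dualizing complex normalized to be $\Z/p^{n}(d)[2d-1]$ on the regular locus.

\begin{Thm} \label{thm:generic}
Let $A$ and $\cF$ be arbitrary.
\begin{enumerate}
\item $\RG(A[1/p], \cF)$ belongs to $D^{b}(\PAlg)$, and $\RG_{c}(A[1/p], \cF)$ belongs to $D^{b}(\IAlg)$.
\item The cup product gives a perfect pairing
\[
\RG(A[1/p], \cF) \otimes^{L} \RG_{c}(A[1/p], D\cF) \to \Q_{p}/\Z_{p}.
\]
\item All cohomology groups of the complexes in \textup{(1)} lie in $\WF$. In particular, they have finitely many connected components.
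\end{enumerate}
\end{Thm}

Part (3) is a $p$-torsion counterpart of Gabber's finiteness theorem. For a dense regular open $k \colon U \to \Spec A[1/p]$ and a local system $\LL$ on $U$, define $\bH^{q}(U, \LL)$ and $\bH^{q}_{c}(U, \LL)$ by taking $\cF = Rk_{*}\LL$ and $\cF = k_{!}\LL$. Then the two dualities displayed at the end of Theorem \ref{thm:duality} hold between the groups $\bH^{*}(U, \LL)$ and $\bH^{*}_{c}(U, \LL^{\vee}(d))$. In degree one this is class field theory in the style of Serre. It says that, up to a finite group, the abelian coverings of $U$ of exponent $p^{n}$, however wildly ramified, correspond to isogenies onto an ind-algebraic group.

\begin{Cor} \label{cor:cft}
Assume that $F$ is algebraically closed.
\begin{enumerate}
\item For $U$ as above, put $\bH^{q}_{c} = \bH^{q}_{c}(U, \Z/p^{n}(d))$. There is an exact sequence
\[
0 \to \Ext^{1}(\bH^{2d-1}_{c}, \Q_{p}/\Z_{p}) \to H^{1}(U, \Z/p^{n}) \to \Hom(\pi_{0}\bH^{2d-2}_{c}, \Q_{p}/\Z_{p}) \to 0
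\]
whose last term is finite.
\item If $d \ge 2$ and $X$ is regular, then
\[
\pi_{0}\bH^{2d-2}(X, \Z/p^{n}(d)) \cong \pi_{1}^{\mathrm{ab}}(X)/p^{n}, \qquad
\bH^{2d-1}(X, \Z/p^{n}(d)) \cong \Z/p^{n}.
\]
\end{enumerate}
\end{Cor}

For finite $F$ we obtain Saito's duality for isolated singularities of any dimension.

\begin{Cor} \label{cor:finite}
Assume that $F$ is finite, $d \ge 2$ and $X$ is regular. Then $H^{q}(X, \Z/p^{n}(r))$ and $H^{2d-q}(X, \Z/p^{n}(d-r))$ are Pontryagin dual locally compact groups. The first is compact for $q \le r$, finite for $r<q<r+d$ and discrete for $q \ge r+d$. In particular, $\Pic(X)/p^{n}$ and $\Br(X)[p^{n}]$ are finite.
\end{Cor}

We do not treat Hasse principles, id\`elic descriptions of these groups, or open subschemes of $X$ that meet the special fiber without containing it.

\subsection{Outline of proof}

Section \ref{sec:herr} treats local systems over a power series ring. We adapt Herr's proof of Tate duality \cite{Her98, Her01} to relative $(\varphi, \Gamma)$-modules (see \cite{AI08, KL15}). The $\varphi$-complex with compact support is ind-algebraic, the $\psi$-complex is pro-algebraic, and local duality pairs them.

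Section \ref{sec:constr} reduces parts (1) and (2) of Theorem \ref{thm:generic} to this case. The cohomology of a regular projective scheme over $A[1/p]$ is a direct summand of the cohomology of a ball in a suitable affine bundle over it. Applying this twice, we reach a ball that is finite \'etale over a power series ring, by a device of Achinger \cite[Proposition 6.6.1]{Ach17}.

Section \ref{sec:finite} proves part (3). The syntomic cohomology of any complete local ring lies in $\WF$ for reasons of semilinear algebra. The \'etale cohomology of $A[1/p]$ is a direct limit of such groups. As it is already known to be pro-algebraic, it is a direct summand of one of them.

The difference between $A[1/p]$ and $X$ is measured by syntomic cohomology modulo $(p, v_{1})$. In Section \ref{sec:v1} we reduce its duality to coherent duality, using the filtrations on Hodge--Tate cohomology studied by Bhatt and Mathew \cite{BM23}. The idea of proving a duality first modulo $(p, v_{1})$ comes from Bhatt and Lurie's treatment of $\Z_{p}$ in \cite{Bha22}. Section \ref{sec:end} combines the two dualities. Finite-dimensionality in the middle range then follows, as in \cite{Suz22}, by showing that the groups are both pro-algebraic and ind-algebraic.


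\section{Notation and ind-pro-algebraic groups} \label{sec:notation}

In this section we recall what we need about ind-pro-algebraic groups and nearby cycles, and we prove a criterion for membership in $\WF$.

Put $W = W(F)$, $\Lambda_{n} = \Z/p^{n}$, $\Lambda = \Lambda_{1}$ and $\Lambda_{\infty} = \Q_{p}/\Z_{p}$. A morphism to $\Lambda_{n}$ is also viewed as a morphism to $\Lambda_{\infty}$. Derived categories are stable $\infty$-categories, and $[M \to M']$ denotes the fiber. The letter $R$ always stands for an ind-rational $F$-algebra. We view the derived category of the ind-rational pro-\'etale site \cite{Suz20} as the full subcategory of hypersheaves among the functors $R \mapsto K(R) \in D(\mathrm{Ab})$. For any functor $K$, let $H^{q}K$ be the sheaf associated with $R \mapsto H^{q}(K(R))$. Put $K^{\vee} = R\sHom(K, \Lambda_{\infty})$. A pairing is perfect if both of its adjoints are isomorphisms. We use the following facts.

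\begin{itemize}
\item[(A1)] $D^{b}(\IPAlg)$ embeds fully faithfully into the derived category of this site. The functor $(\,\cdot\,)^{\vee}$ interchanges $D^{b}(\PAlg)$ and $D^{b}(\IAlg)$, and the dual of a pro- or ind-algebraic group lies in degrees $0$ and $1$ (\cite[Propositions 2.3.4 and 2.4.1]{Suz20}). We call a functor pro- or ind-algebraic if it lies in the corresponding one of these two categories. Both properties pass to cones and direct summands of functors.

\item[(A2)] Let $P$ be a $W_{n}(F)$-module that is discrete or linearly compact. Then $\underline{P}(R) = P \mathbin{\hat{\otimes}}_{W} W(R)$ is ind- or pro-algebraic, respectively. This construction is exact, and it is functorial for continuous maps that are semilinear over a power of Frobenius. If $P$ is the dual of a discrete $F$-vector space $Q$, then $\underline{P} \otimes^{L} \underline{Q} \to \Ga \to \Lambda_{\infty}[1]$ is perfect, where the last morphism is the Artin--Schreier class (loc.\ cit.).

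\item[(A3)] Subobjects and quotients of ind-algebraic groups are ind-algebraic. A group that is both pro- and ind-algebraic is algebraic. The class $\WF$ is closed under extensions and under passing to pro-algebraic quotients (\cite[Section 2]{Suz22}).

\item[(A4)] Let $K \otimes^{L} K' \to \Lambda_{\infty}$ be perfect, with $K$ bounded and all $H^{q}K \in \WF$. Then all $H^{q}K' \in \WF$. Moreover, $(H^{q}K)^{0}$ is Serre dual to $(H^{1-q}K')^{0}$, and $\pi_{0}H^{q}K$ is Pontryagin dual to $\pi_{0}H^{-q}K'$. For such a $K$ one may always take $K' = K^{\vee}$ (\cite[Proposition 2.8]{Suz22}, \cite[Proposition 3.1.7]{Suz21}).
\end{itemize}

\begin{Prop} \label{prop:pencil}
Let $\Sigma = W_{n}(F)[[T_{1}, \dots, T_{N}]]$, with the Frobenius lift $T_{i} \mapsto T_{i}^{p}$. Let $\alpha, \beta \colon P \to P'$ be maps of finite $\Sigma$-modules, with $\alpha$ Frobenius-semilinear and $\beta$ linear. Then the kernel and the cokernel of $\alpha - \beta \colon \underline{P} \to \underline{P}'$ are pro-algebraic groups in $\WF$.
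\end{Prop}

\begin{proof}
For the cokernel, use (A3). For the kernel, define a decreasing sequence of submodules by $P_{0} = P$ and $P_{k+1} = \alpha^{-1}(\beta P_{k})$, and let $Q = \bigcap P_{k}$. By induction the kernel lies in each $\underline{P_{k}}$, hence in $\underline{Q}$. Linear compactness gives $\alpha Q \subset \bigcap \beta P_{k} = \beta Q$. Replacing $(P, P')$ by $(Q, \beta Q)$, we may assume that $\beta$ is surjective.

Let $\mathfrak{t} = (T_{1}, \dots, T_{N})$, and let $G_{k}$ be the kernel of $\alpha - \beta$ on $\underline{\mathfrak{t}^{k}P}$. For $k \ge 1$, the map induced by $\alpha - \beta$ on the $k$-th $\mathfrak{t}$-adic graded pieces is the linear surjection $-\beta$. By completeness, $\alpha-\beta$ maps $\underline{\mathfrak{t}^{k}P}$ onto $\underline{\mathfrak{t}^{k}P'}$. So $G_{k}/G_{k+1}$ is the group attached to the kernel of this linear surjection, and it is connected and algebraic. Hence $G_{1} \in \WF$. Since $G_{0}/G_{1}$ is algebraic, $G_{0} \in \WF$.
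\end{proof}

For a quasi-compact separated scheme $S$, let $j \colon S[1/p] \to S$ and $i \colon S \otimes \F_{p} \to S$ be the inclusions. For a constructible closed subset $T \subset V(p)$ and a bounded torsion complex $\cF$ on $S[1/p]$, put
\[
\Phi_{T}(S, \cF) = R\Gamma_{T}(S \otimes \F_{p}, i^{*}Rj_{*}\cF) \cong R\Gamma_{T}(S, j_{!}\cF)[1].
\]
The first description provides pullbacks and cup products $\Phi_{T} \otimes^{L} \Phi_{T'} \to \Phi_{T \cap T'}$. We also have the following properties.

\begin{itemize}
\item[(B1)] For $f \colon S' \to S$ proper, $\Phi_{f^{-1}T}(S', \cF) \cong \Phi_{T}(S, Rf_{*}\cF)$.
\item[(B2)] A ring homomorphism that is an isomorphism modulo all powers of a finitely generated ideal defining $T$ induces an isomorphism on $\Phi_{T}$. If $B$ is henselian along $p$, then $\Phi_{V(p)}(B, \cF) \cong R\Gamma(B[1/p], \cF)$. These are the theorems of Fujiwara--Gabber and Gabber; see \cite[Section 6]{BM21} for non-noetherian rings.
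\end{itemize}
In particular,
\[
\RG(A[1/p], \cF)(R) = \Phi_{V(p)}(A_{R}, \cF), \qquad
\RG_{c}(A[1/p], \cF)(R) = \Phi_{V(\m)}(A_{R}, \cF).
\]
Both functors commute with pushforward along finite homomorphisms. Note also that $A \to A_{R}$ is flat and is relatively perfect modulo $p$, as one checks for power series rings.


\section{Local systems over power series rings} \label{sec:herr}

In this section we prove duality for local systems in the basic case
\[
A = \OO[[x_{1}, \dots, x_{N}]], \qquad \OO = W[\zeta_{p^{2}}], \qquad d = N+1.
\]

Adjoining all $p$-power roots of $1$ and of the $1+x_{i}$ gives a Galois tower over $A[1/p]$ with group $\Gamma = \Z_{p}(1)^{N} \rtimes (1+p^{2}\Z_{p})$. The $p$-adic completion of the tower is perfectoid. Its tilt is the $\mu$-adically completed perfection of
\[
E^{+} = F[[y_{0}, \dots, y_{N}]], \qquad \mu = y_{0}.
\]
Here $t_{i} = 1+y_{i}$ corresponds to the chosen roots of $1$ if $i=0$, and of $1+x_{i}$ otherwise. For $s \ge 2$, let $\sigma_{i,s} \in \Gamma$ be the element that multiplies $t_{i}$ by $t_{0}^{p^{s}}$ and fixes the other $t_{k}$. These $d$ elements generate an open normal subgroup $\Gamma_{s}$. The groups $\Gamma$ and $\Gamma_{s}$ are uniform pro-$p$ groups of dimension $d$. Write $C_{\Gamma}(\,\cdot\,)$ for the complex of continuous cochains.

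Put $E = E^{+}[1/\mu]$, with the $\mu$-adic topology. Let $\LL$ be a local system of $\F_{p}$-vector spaces on $\Spec A[1/p]$. Finite \'etale coverings are invariant under tilting, completion and perfection. So $\LL$ gives a $\Gamma$-equivariant local system on $\Spec E$. Equivalently, it gives a finite projective $E$-module $M$ with commuting continuous semilinear actions of $\varphi$ and $\Gamma$ such that $\varphi^{*}M \cong M$.

For $I \subset \{1, \dots, N\}$, let $E^{+}_{R,I}$ be the $\mu$-adic completion of $R[[y_{0}, \dots, y_{N}]][y_{i}^{-1} : i \in I]$. It is flat over $E^{+}$. A subscript $(R,I)$ denotes base change to this ring, and we omit $I$ if it is empty. We write $\Tot_{I}$ for the total complex with the $I$-th term in degree $|I|$.

\begin{Prop} \label{prop:herr}
There are isomorphisms, functorial in $R$ and compatible with products,
\begin{align*}
\RG(A[1/p], \LL)(R) &\cong C_{\Gamma}[M_{R} \xrightarrow{\varphi-1} M_{R}], \\
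\RG_{c}(A[1/p], \LL)(R) &\cong \Tot_{I} C_{\Gamma}[M_{R,I} \xrightarrow{\varphi-1} M_{R,I}].
\end{align*}
\end{Prop}

\begin{proof}
Let $B$ be the $p$-adic completion of $A_{R}[x_{i}^{-1} : i \in I]$. By (B2) and the \v{C}ech description of cohomology with supports, it suffices to compute $R\Gamma(B[1/p], \LL)$ functorially. Let $B_{\infty}$ be the completed tower over $B$. Since $x_{i}$ and $y_{i}$ correspond to each other modulo $p$, its tilt is the completed perfection of $E^{+}_{R,I}$.

By Galois descent and (B2), $R\Gamma(B[1/p], \LL)$ is the totalization of the cohomology of the rings of continuous functions $\mathcal{C}(\Gamma^{k}, B_{\infty})[1/p]$. \'Etale cohomology is invariant under tilting (\cite{KL15}, \cite[Section 2.2]{CS24}), completion and perfection. So we may use the rings $\mathcal{C}(\Gamma^{k}, E^{+}_{R,I})[1/\mu]$ instead. Now apply the Artin--Schreier sequence.
\end{proof}

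Choose a $\Gamma$-stable finite $E^{+}$-submodule $L \subset M$ with $L[1/\mu] = M$. Multiplying it by a power of $\mu$, we arrange that $\varphi(L) \subset \mu L$. We have
\[
M_{R} = \bigoplus_{a \in \{0, \dots, p-1\}^{d}} t^{a}\varphi(M_{R}).
\]
Let $\psi$ be the left inverse of $\varphi$ that kills the summands with $a \ne 0$. It commutes with $\Gamma$.

\begin{Prop} \label{prop:psi}
The complex $C_{\Gamma}(M_{R}^{\psi=0})$ is acyclic.
\end{Prop}

\begin{proof}
Choose $b \ge 0$ with $\mu^{b}L \subset E^{+}\varphi(L)$, and let $\sigma = \sigma_{i,s}$. On $E_{R}$, the operator $\sigma - 1$ raises the $\mu$-adic order by at least $p^{s}-1$. Let $c \le p^{s}$ be maximal with $(\sigma-1)L \subset \mu^{c}L$. By continuity, $c > b$ for large $s$. Writing an element of $L$ as $\mu^{-b}\sum e_{k}\varphi(l_{k})$ with $e_{k} \in E^{+}$ and $l_{k} \in L$, we find
\[
c \ge \min(p^{s}-1, pc) - b.
\]
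Since $pc - b > c$, this forces $c \ge p^{s}-1-b$. So we can fix $s$ such that every $\sigma_{i,s}-1$ raises the filtration $\{\mu^{k}L_{R}\}_{k \in \Z}$ of $M_{R}$ by more than $p^{s-1}$.

By the Hochschild--Serre spectral sequence, it suffices to show that each $t^{a}\varphi(M_{R})$ with $a \ne 0$ has no $\Gamma_{s}$-cohomology. Identify this module with $M_{R}$. Then $\sigma_{i,s}$ acts as $t_{0}^{a_{i}p^{s-1}}\sigma_{i,s}$. For this new action, $\sigma_{i,s}-1$ raises the filtration by at least $p^{s-1}$, and its term of that order is multiplication by $a_{i}\mu^{p^{s-1}}$.

Let $\mathfrak{a}$ be the augmentation ideal of $\F_{p}[[\Gamma_{s}]]$. The associated graded ring is the polynomial ring on the $\sigma_{i,s}-1$ (\cite{Laz65}). Hence $\F_{p}$ has a finite free resolution whose differentials agree modulo $\mathfrak{a}^{2}$ with those of the Koszul complex on these elements. It gives a complex computing the cohomology in question, with a complete and exhaustive filtration. The associated graded complex is the Koszul complex of $(a_{i}\mu^{p^{s-1}})_{i}$ on $(L_{R}/\mu)[\mu^{\pm 1}]$. It is acyclic because some $a_{i}$ is non-zero.
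\end{proof}

\begin{Prop} \label{prop:powerseries}
The functor $\RG(A[1/p], \LL^{\vee})$ is pro-algebraic, and $\RG_{c}(A[1/p], \LL)$ is ind-algebraic. There is a morphism $\RG_{c}(A[1/p], \Lambda) \to \Lambda[1-2d]$, independent of $\LL$, for which the cup product pairing between them is perfect.
\end{Prop}

\begin{proof}
Let $\mathfrak{n}$ be the maximal ideal of $E^{+}$, and put $Q = H^{d}_{\mathfrak{n}}(L)$ and $P = \Hom_{E^{+}}(L, E^{+})$. Then $P$ is a lattice in the module $M' = \Hom_{E}(M, E)$ attached to $\LL^{\vee}$.

The operator $\varphi$ is topologically nilpotent on $L_{R,I}$. So in Proposition \ref{prop:herr} we may replace $M_{R,I}$ by $(M/L)_{R,I}$. The complex $\Tot_{I}(M/L)_{R,I}$ computes $R\Gamma_{\mathfrak{n}}(L)[1] \otimes_{F} R$. For $k<d$, the module $H^{k}_{\mathfrak{n}}(L)$ is killed by a power of $\mu$, because $M$ is projective. Hence $\varphi$ is nilpotent on it. Therefore
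\begin{equation} \label{eq:ind}
\RG_{c}(A[1/p], \LL) \cong C_{\Gamma}[\underline{Q} \xrightarrow{\varphi-1} \underline{Q}][-N].
\end{equation}

By Proposition \ref{prop:psi}, the morphism
\[
(1, \psi) \colon [M'_{R} \xrightarrow{\varphi-1} M'_{R}] \to [M'_{R} \xrightarrow{1-\psi} M'_{R}]
\]
induces an isomorphism on $\Gamma$-cohomology. The identity $\langle \psi b, l \rangle = \psi\langle b, \varphi l \rangle$ gives $\psi(\mu^{-pk-1}P_{R}) \subset \mu^{-k}P_{R}$. So $\psi$ preserves $P_{R}$ and is locally nilpotent on $M'_{R}/P_{R}$. Therefore
\begin{equation} \label{eq:pro}
\RG(A[1/p], \LL^{\vee}) \cong C_{\Gamma}[\underline{P} \xrightarrow{1-\psi} \underline{P}].
\end{equation}
Computing $\Gamma$-cohomology with a finite free resolution, we see that \eqref{eq:ind} is ind-algebraic and \eqref{eq:pro} is pro-algebraic.

For $h \in E_{R,\{1, \dots, N\}}$, let $\res(h) \in R$ be the residue of $h \dlog t_{0} \wedge \dots \wedge \dlog t_{N}$. This gives a morphism $\Tot_{I}E_{R,I} \to R[-N]$ that kills $\Tot_{I}E^{+}_{R,I}$. It is $\Gamma$-invariant because the logarithmic form is. The operator $\psi$ is the Cartier operator with respect to this form, so
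\[
\res(\psi h)^{p} = \res(h), \qquad \res(\varphi h) = \res(h)^{p}.
\]
Together with $H^{d}(\Gamma, \F_{p}) \cong \F_{p}$, we obtain a morphism
\[
\RG_{c}(A[1/p], \Lambda) \to [\Ga \xrightarrow{\varphi-1} \Ga][-N-d] = \Lambda[1-2d].
\]

The product on the two-term $\varphi$-complexes is
\[
(a,b) \cdot (a',b') = \bigl(\langle a,a' \rangle,\ \langle a,b' \rangle + \langle b, \varphi a' \rangle\bigr).
\]
We have $\res\langle b, \varphi a' \rangle = (\res\langle \psi b, a' \rangle)^{p}$. So in terms of \eqref{eq:pro} and \eqref{eq:ind}, the pairing is induced by
\[
(a,b) \cdot (a',b') = \bigl(\res\langle a,a' \rangle,\ \res\langle a,b' \rangle + (\res\langle b,a' \rangle)^{p}\bigr).
\]
The two terms of degree one pair to zero. It therefore suffices to show that the pairings of the degree zero term of one complex with the degree one term of the other are perfect. Up to the Frobenius automorphism of $\Ga$ and a shift, both are
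\[
C_{\Gamma}(\underline{P}) \otimes^{L} C_{\Gamma}(\underline{Q}) \to \Ga[-d] \to \Lambda[1-d].
\]
By local duality, $P$ is the $F$-linear dual of $Q$. By Poincar\'e duality for $\Gamma$ (\cite{Laz65}), $H^{k}(\Gamma, P)$ is then the dual of $H^{d-k}(\Gamma, Q)$. We conclude by (A2).
\end{proof}


\section{Duality for constructible sheaves} \label{sec:constr}

In this section we prove parts (1) and (2) of Theorem \ref{thm:generic}. We freely use constructibility, purity and biduality on excellent schemes of characteristic zero (\cite{SGA4, ILO14}).

Let $A$ be a power series ring over $W$ or $\OO$, and put $S = \Spec A[1/p]$. Let $\pi \colon \mathbb{A}^{s}_{S} \to S$ be an affine space with coordinates $u = (u_{1}, \dots, u_{s})$. Let $\cG$ be a constructible complex on it, extended by zero to $\mathbb{P}^{s}_{S}$. For $T = V(p)$ or $V(\m)$, properties (B2) and (B1) give a morphism
\begin{equation} \label{eq:t}
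t \colon \Phi_{T \times 0}(A_{R}[[u]], \cG) \cong \Phi_{T \times 0}(\mathbb{P}^{s}_{A_{R}}, \cG)
\to \Phi_{\mathbb{P}^{s}_{T}}(\mathbb{P}^{s}_{A_{R}}, \cG) \cong \Phi_{T}(A_{R}, R\pi_{!}\cG).
\end{equation}
It satisfies the projection formula for classes pulled back from $A_{R}$.

We use it first to define the trace. Let $A_{0} = W[[x_{1}, \dots, x_{N}]]$ and $\omega = \Lambda_{n}(N+1)[2N+1]$. Define
\[
\tau \colon \RG_{c}(A_{0}[1/p], \omega) \xrightarrow{t} \RG(W[1/p], \Lambda_{n}(1))[1] \to \Lambda_{n},
\]
where the second morphism is given by the valuation (\cite[Section 3]{Suz20}). For a projective morphism $f \colon Z \to \Spec A_{0}[1/p]$, define $\RG(Z, \,\cdot\,)$ and $\RG_{c}(Z, \,\cdot\,)$ through $Rf_{*}$, and put $\omega_{Z} = f^{!}\omega$. Adjunction gives
\[
\tau_{Z} \colon \RG_{c}(Z, \omega_{Z}) \to \Lambda_{n}.
\]
A closed point $z \in Z$ is finite over $W[1/p]$. The composite of $\tau_{Z}$ with the Gysin morphism of $z$ is the valuation of the norm from $z$, which is a non-zero morphism. For a general complete local domain we define the trace in this way through a Noether normalization.

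Until Proposition \ref{prop:constr}, let $n=1$ and $A = \OO[[x_{1}, \dots, x_{N}]]$, and trivialize the Tate twists. Call a regular projective $S$-scheme $Z$ \emph{good} if $\RG(Z, \Lambda)$ is pro-algebraic, $\RG_{c}(Z, \Lambda)$ is ind-algebraic, and the pairing
\[
\RG(Z, \Lambda) \otimes^{L} \RG_{c}(Z, \omega_{Z}) \to \Lambda_{\infty}
\]
is perfect for some morphism $\tau' \colon \RG_{c}(Z, \omega_{Z}) \to \Lambda_{\infty}$. In that case every such morphism is a multiple of $\tau'$ by an element of $H^{0}(Z, \Lambda)$. So the pairing is perfect for every morphism that is non-zero on each connected component of $Z$, and in particular for $\tau_{Z}$.

For a closed subscheme $J \subset \mathbb{A}^{s}_{S}$, let $\hat{J}$ be its pullback to $\Spec A[[u]][1/p]$. It is regular if $J$ is.

\begin{Prop} \label{prop:retract}
Let $Z$ be a regular projective $S$-scheme. Let $g \colon J \to Z$ be a torsor under a vector bundle of rank $c$, with a closed immersion $J \subset \mathbb{A}^{s}_{S}$. Assume that
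\[
t \colon H^{2c}\Phi_{V(p,u)}(A[[u]], \Lambda_{J}) \to H^{2c}(Z, Rg_{!}\Lambda) = H^{0}(Z, \Lambda)
\]
sends some class $\vartheta$ to $1$. If $\hat{J}$ is good, then so is $Z$.
\end{Prop}

\begin{proof}
Consider the morphisms
\begin{gather*}
\RG(Z, \Lambda) \xrightarrow{g^{*}} \RG(\hat{J}, \Lambda) \xrightarrow{\rho} \RG(Z, \Lambda), \\
\RG_{c}(Z, \omega_{Z}) \xrightarrow{\sigma} \RG_{c}(\hat{J}, \omega_{\hat{J}}) \xrightarrow{t} \RG_{c}(Z, \omega_{Z}),
\end{gather*}
where $\rho(b) = t(b \cup \vartheta)$ and $\sigma(a) = g^{*}a \cup \vartheta$. Here $b \cup \vartheta$ has support in $V(p,u)$, and $g^{*}a \cup \vartheta$ has support in $V(\m, u)$. Both composites are the identity by the projection formula. Hence the two functors for $Z$ are pro- and ind-algebraic, respectively.

The morphism $\tau_{Z} \circ t$ is non-zero at every closed point of $\hat{J}$, so it gives a perfect pairing for $\hat{J}$. By the projection formula again, $g^{*}$ is adjoint to $t$ and $\rho$ is adjoint to $\sigma$. Thus the duality morphisms for $Z$ are retracts of those for $\hat{J}$, and they are isomorphisms.
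\end{proof}

\begin{Prop} \label{prop:closed}
Every regular closed subscheme $Z \subset S$ is good.
\end{Prop}

\begin{proof}
We may assume that $Z$ is connected. All differentials below are continuous differentials over $\OO$. By the Jacobian criterion, the tangent bundle of $Z$ is a direct summand of $\OO_{Z}^{N}$. Write it as the kernel of an idempotent matrix $e$, and let $J \subset \mathbb{A}^{N}_{Z}$ be the vector bundle defined by $u = eu$. The Gysin class of the zero section serves as $\vartheta$. So it suffices to show that $\hat{J}$ is good.

Let $B$ be the image of $A[[u]]$ in $\OO(\hat{J})$. Then $B[1/p]$ is regular, and all of its maximal ideals have height $N$. On $\hat{J}$ we have $e\,dx = 0$ and $(1-e)\,du = (de)u$. Put $h = x + p^{k}u$. Then
\[
e\,dh = p^{k}e\,du, \qquad (1-e)\,dh = dx + p^{k}(de)u.
\]
For large $k$, the last expression is $(1+pH)\,dx$ for a matrix $H$ with entries in $B$, and $1+pH$ is invertible. Hence the span of $dh_{1}, \dots, dh_{N}$ contains $dx$, $e\,du$ and $(1-e)\,du$. So it is all of $\Omega^{1}_{B}[1/p]$.

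Choose $b_{1}, \dots, b_{N} \in B$ lifting a system of parameters of $B/p$, and put
\[
f_{i} = b_{i}^{p^{l}} + ph_{i}.
\]
For large $l$ we have $df = p(1+pH')\,dh$ with $H'$ integral. The homomorphism $\OO[[T_{1}, \dots, T_{N}]] \to B$ sending $T_{i}$ to $f_{i}$ is finite. After inverting $p$ it is unramified, and it is flat since both rings are regular of the same dimension. So $\hat{J}$ is finite \'etale over $\OO[[T]][1/p]$. The direct image of $\Lambda$ is a local system, self-dual through the trace form. By Proposition \ref{prop:powerseries}, $\hat{J}$ is good.
\end{proof}

\begin{Prop} \label{prop:projective}
Every regular projective $S$-scheme $Z$ is good.
\end{Prop}

\begin{proof}
By Jouanolou's device, there is a torsor $J \to Z$ under a vector bundle with $J$ affine. Embed $J$ in $\mathbb{A}^{s}_{S}$, and let $\cG$ be the extension of $\Lambda_{J}$ by zero to $\mathbb{P}^{s}_{S}$. The element $1 \in H^{0}(Z, \Lambda)$ is a class $\xi \in H^{2c}(\mathbb{P}^{s}_{S}, \cG)$. By Propositions \ref{prop:retract} and \ref{prop:closed}, it suffices to show that $\xi$ lifts to a class $\vartheta$ supported at the origin after we replace the coordinates $u$ by $p^{k}u$ for a large $k$.

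The obstruction lies in the cohomology of $i^{*}Rj_{*}\cG$ on the complement of the origin in the special fiber of the rescaled projective space. Cover this complement by the $s$ standard charts. For a non-empty set $I$ of indices and $a \in I$, the corresponding intersection of charts is the special fiber of
\[
C_{k} = A[u_{b}/u_{a},\ u_{a}/u_{b'},\ p^{-k}u_{a}^{-1} : 1 \le b \le s,\ b' \in I].
\]
By (B2) it contributes $R\Gamma(C_{k}^{h}[1/p], \cG)$, where $h$ denotes henselization along $p$.

Let $C = \varinjlim_{k} C_{k}^{h}$. The ideal $u_{a}^{-1}C[1/p]$ of $C[1/p]$ is contained in $pC$. It is therefore henselian, since this property passes to smaller ideals and depends only on the ideal as a non-unital ring. The sheaf $\cG$ vanishes on its zero locus. By Gabber's affine base change theorem, $R\Gamma(C[1/p], \cG) = 0$. So the obstruction vanishes for large $k$.
\end{proof}

\begin{Prop} \label{prop:constr}
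Parts \textup{(1)} and \textup{(2)} of Theorem \ref{thm:generic} hold.
\end{Prop}

\begin{proof}
By finite pushforward we may assume that $A = A_{0}$. The complexes $\cF$ that satisfy the assertions form a thick subcategory, so we may assume that $n=1$.

Let $\nu$ be the cyclic covering given by $\zeta_{p^{2}}$. The exact sequence $0 \to \Lambda \to \nu_{*}\Lambda \to \nu_{*}\Lambda \to \Lambda \to 0$ defines a class in $H^{2}(\Q_{p}, \Lambda)$, whose square is zero. Hence $\cF$ is a direct summand of an iterated extension of shifts of $\nu_{*}\nu^{*}\cF$. This reduces us to $A = \OO[[x_{1}, \dots, x_{N}]]$.

By Proposition \ref{prop:projective}, it remains to see that the complexes $Rf_{*}\Lambda$, for $f \colon Z \to S$ projective and $Z$ regular, generate all constructible complexes. We use induction on the dimension of the support. Modulo smaller supports, we may take $\cF$ to be the extension by zero of a local system on an integral regular subscheme $V$. Let $V' \to V$ be the covering attached to a Sylow $p$-subgroup of its monodromy group. The local system is a summand of the direct image of a unipotent local system on $V'$. So we may take it to be the direct image of $\Lambda_{V'}$. Normalize the closure of $V$ in $V'$, and resolve the result by a blow-up with center outside $V'$ (\cite{Tem08}; we are in characteristic zero). For the resulting $f$, the complex $Rf_{*}\Lambda$ agrees with $\cF$ modulo smaller supports.
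\end{proof}

It follows that the trace is determined by its restrictions to closed points, so it does not depend on the Noether normalization.


\section{Syntomic cohomology and finiteness} \label{sec:finite}

In this section we prove part (3) of Theorem \ref{thm:generic}. From now on $A$ is again as in the introduction, and we fix a finite injection $W[[x_{1}, \dots, x_{d-1}]] \to A$.

We first recall the results on prismatic cohomology that we need. For a ring $B$, let $\Delta_{B}\{r\}$ be the twisted absolute prismatic cohomology, $\cN^{\ge i}$ its Nygaard filtration, and $\overline{\Delta}_{B}\{r\}$ its reduction modulo the prismatic ideal $I$. Put
\[
C_{i} = \cN^{i}\Delta_{B}/p, \qquad V_{r} = \overline{\Delta}_{B}\{r\}/p, \qquad \Omega_{i} = (L\Omega^{i}_{B}/p)[-i].
\]
These form graded algebras over $B/p$, and we call the subscript the weight. Call $B$ \emph{basic} if it is $p$-torsion-free and quasiregular semiperfectoid. On basic rings all of these objects are discrete. Their values on other rings are obtained by quasisyntomic descent and left Kan extension.

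\begin{itemize}
\item[(S1)] For a scheme $S$ with $p$-adic completion $\hat{S}$, there is a distinguished triangle
\[
R\Gamma(S, j_{!}\mu_{p^{n}}^{\otimes r}) \to R\Gamma(S, \Lambda_{n}(r)) \to R\Gamma(\hat{S}, \Lambda_{n}(r)).
\]
The last term vanishes for $r<0$. On affines it is the fiber of $\varphi - \can \colon \cN^{\ge r}\Delta_{B}\{r\}/p^{n} \to \Delta_{B}\{r\}/p^{n}$, and Nygaard completion does not change this fiber (\cite[Sections 7.4 and 8.4]{BL22}).

\item[(S2)] There is a class $v_{1} \in H^{0}(\Z, \Lambda(p-1))$ whose inversion turns the cohomology of $\Lambda(*)$ on $B$ into that of $\mu_{p}^{\otimes *}$ on $B[1/p]$ (\cite[Theorem 8.5.1]{BL22}, \cite{BM23}). On a basic ring, $v_{1}$ generates $I\Delta_{B}\{p-1\}/p$ and lies in $\cN^{\ge p}$. Its class $\theta \in C_{p}$ is a non-zero-divisor, and $\varphi$ induces a $B$-linear isomorphism $C_{*}[1/\theta] \cong V_{*}$ (\cite[Section 2]{BM23}). We put $G_{*} = C_{*}/\theta$.

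\item[(S3)] There is a distinguished triangle $G_{*} \to \Omega_{*} \to \Omega_{*-p}$ of graded $G_{*}$-modules whose first morphism is multiplicative. Indeed, on basic rings $C_{*} = \pi_{2*}(\mathrm{THH}(B)/p)$ and $\Omega_{*} = \pi_{2*}(\mathrm{HH}(B)/p)$ by \cite{BMS19}. By B\"okstedt's calculation, the homotopy of $\mathrm{THH}(\Z)/(p, \theta)$ is $\F_{p}$ in degrees $0$ and $2p-1$ and zero elsewhere. Tensor its Postnikov filtration with $\mathrm{THH}(B)$ over $\mathrm{THH}(\Z)$.

\item[(S4)] Let $B$ be $p$-complete, and let $\mathfrak{b} \ni p$ be a henselian ideal. The fiber of $R\Gamma(B, \Lambda_{n}(r)) \to R\Gamma(B/\mathfrak{b}, \Lambda_{n}(r))$ lies in degrees $\le r$. Moreover, $R\Gamma(B, \Lambda(r))$ lies in degrees $\le r+1$, and $H^{r+1}(B, \Lambda(r))$ is a quotient of $\Omega^{r}_{B/\mathfrak{b}}$ (\cite[Theorems 5.1 and 5.2, Corollary 5.43]{AMMN22}).

\item[(S5)] Let $B$ be regular and $p$-torsion-free. Then the Nygaard filtration is complete, and the fiber of $C_{i} \to V_{i}$ has Tor-amplitude in degrees $\ge i+2$ over $B/p$. For $r \ge 0$, the morphism $\Lambda_{n}(r) \to Rj_{*}\mu_{p^{n}}^{\otimes r}$ is an isomorphism in degrees $<r$ and injective in degree $r$ (\cite[Section 4 and Theorem 1.8]{BM23}).
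\end{itemize}

Let $B$ be a $p$-torsion-free finite $A$-algebra. The cotangent complex of $B/p$ over $\F_{p}$ is pseudo-coherent, and that of $B_{R}/p$ over $B/p$ vanishes. By (S3), the complexes $G_{i}$ and $C_{i}$ are therefore pseudo-coherent, and they commute with the base change $B \to B_{R}$.

By a \emph{complex of algebras} $B^{\bullet}$ we mean a bounded complex of the following kind. Its terms are formal finite direct sums of finite $A$-algebras that are domains with $p \ne 0$. Its differentials are matrices of formal $\Lambda_{n}$-linear combinations of $A$-algebra homomorphisms. A functor from $A$-algebras to $D(\Lambda_{n})$ extends to such complexes by totalization.

\begin{Prop} \label{prop:synW}
Let $B^{\bullet}$ be a complex of algebras. The cohomology sheaves of the functor $R \mapsto R\Gamma(B^{\bullet}_{R}, \Lambda_{n}(r))$ are pro-algebraic groups in $\WF$.
\end{Prop}

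\begin{proof}
We may assume that $r \ge 0$. First let $B$ be basic. We have $I \subset \cN^{\ge p} + p\Delta_{B}$ and $\varphi(\cN^{\ge b}\Delta_{B}\{r\}) \subset I^{b-r}\Delta_{B}\{r\}$. So there is an integer $a \ge r$, depending only on $n$ and $r$, such that $\varphi$ maps $\cN^{\ge b}$ into $\cN^{\ge b+1}$ modulo $p^{n}$ for all $b \ge a$. Hence
\begin{equation} \label{eq:trunc}
R\Gamma(B, \Lambda_{n}(r)) \cong [\mathcal{P}(B) \xrightarrow{\varphi - \can} \mathcal{P}'(B)],
\end{equation}
where $\mathcal{P}$ and $\mathcal{P}'$ are the quotients of $\cN^{\ge r}\Delta_{B}\{r\}$ and $\Delta_{B}\{r\}$ by $p^{n}$ and $\cN^{\ge a}$.

The kernel of $\Delta_{B}/(p^{n}, \cN^{\ge a}) \to B/p$ is nilpotent of bounded exponent. So for a fixed large $e$, the formula
\[
(b_{0}, \dots, b_{n-1}) \mapsto \sum_{i} p^{i}\tilde{b}_{i}^{\,p^{e-i}},
\]
with arbitrary lifts $\tilde{b}_{i}$, defines a natural ring homomorphism from $W_{n}(B/p)$ to $\Delta_{B}/(p^{n}, \cN^{\ge a})$ that commutes with Frobenius. Thus $\mathcal{P}(B)$ and $\mathcal{P}'(B)$ are $W_{n}(B/p)$-modules, $\can$ is linear, and $\varphi$ is semilinear. By descent and left Kan extension, this structure and \eqref{eq:trunc} extend to all $p$-complete $B$.

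Let $\Sigma_{R} = W_{n}(R)[[T_{1}, \dots, T_{d-1}]]$ act on $\mathcal{P}(B_{R})$ and $\mathcal{P}'(B_{R})$ through $T_{i} \mapsto [x_{i}]$, for $B$ a term of $B^{\bullet}$. These complexes have finite filtrations with graded pieces $C_{i}$, on which $\Sigma_{R}$ acts through the $e$-th power of the Frobenius of $R[[x]]$. It follows that $P = H^{q}\mathcal{P}(B^{\bullet})$ is a finite $\Sigma_{F}$-module, and that
\[
H^{q}\mathcal{P}(B^{\bullet}_{R}) = P \otimes_{\Sigma_{F}} \Sigma_{R} = \underline{P}(R).
\]
The same holds for $\mathcal{P}'$. Now apply Proposition \ref{prop:pencil} to the long exact sequence of \eqref{eq:trunc}.
\end{proof}

\begin{Prop} \label{prop:etaleW}
Part \textup{(3)} of Theorem \ref{thm:generic} holds.
\end{Prop}

\begin{proof}
By (A4) and Proposition \ref{prop:constr}, it suffices to treat $G = \bH^{q}(A[1/p], \cF)$.

For a finite $A$-algebra $B$, let $\Lambda_{B}$ be the direct image of the constant sheaf $\Lambda_{n}$ on $\Spec B[1/p]$. Every constructible sheaf embeds in a finite sum of sheaves $\Lambda_{B'}$ with $B'$ a normal domain (\cite[IX, 2.14]{SGA4}). Fix such a $B'$, with geometric generic point $\eta$, and let $B''$ run through its normalizations in finite extensions of its fraction field. For a constructible sheaf $\cG$, the groups $\Hom(\cG, \Lambda_{B''})$ have injective transition maps, and their union is $\Hom(\cG_{\eta}, \Lambda_{n})$. For $\cG = \Lambda_{B}$, this union is the free $\Lambda_{n}$-module on the $\eta$-valued points of $\Spec B$. So after enlarging $B'$, any morphism $\Lambda_{B} \to \Lambda_{B'}$ is uniquely a linear combination of algebra homomorphisms.

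Construct a right resolution of $\cF$ term by term, enlarging each new term in this way, and stop in degree $q+1$. This gives a complex of algebras $B^{\bullet}$ such that $G$ is the $q$-th cohomology sheaf of $R \mapsto R\Gamma(B^{\bullet}_{R}[1/p], \Lambda_{n})$.

Let $w = (p-1)p^{n-1}$. By (S5), a generator of $\mu_{p^{n}}^{\otimes w}$ over $\Q_{p}$ comes from a class $v \in H^{0}(\Z_{p}, \Lambda_{n}(w))$. Modulo $p$, it is a unit times a power of $v_{1}$. Let $G_{k}$ be the $q$-th cohomology sheaf of $R \mapsto R\Gamma(B^{\bullet}_{R}, \Lambda_{n}(kw))$. By (S2), $G$ is the direct limit of the $G_{k}$ along $v$. Each $G_{k}$ is a pro-algebraic group in $\WF$ by Proposition \ref{prop:synW}. By Proposition \ref{prop:constr}, $G$ is pro-algebraic, so it is a compact object of $\IPAlg$. Hence the identity of $G$ factors through some $G_{k}$. By (A3), $G \in \WF$.
\end{proof}

Theorem \ref{thm:generic} is now proved.


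\section{Duality modulo $v_{1}$} \label{sec:v1}

For the rest of the paper, assume that $d \ge 2$ and $X$ is regular. In this section we prove a duality for the cones
\[
\mathbf{K}_{r} = \mathrm{cone}\bigl(v_{1} \colon \RG(X, \Lambda(r-p+1)) \to \RG(X, \Lambda(r))\bigr).
\]
By (S1), they depend only on the formal schemes $\hat{X}_{R}$. Put
\[
Y = X \otimes \F_{p}, \qquad m = d+p-1.
\]

We begin with coherent duality. The scheme $Y$ is Gorenstein, and it is finite flat over the punctured spectrum $Y_{0}$ of $F[[x_{1}, \dots, x_{d-1}]]$. Let $\omega_{Y}$ be the exceptional inverse image of $\Omega^{d-1}_{Y_{0}}$, with its Cartier operator $\kappa$. The trace, the residue and the Artin--Schreier class give a morphism
\[
\rho \colon \RG(Y, \omega_{Y}) \to \Ga[2-d] \to \Lambda_{\infty}[3-d]
\]
with $\rho \circ \kappa = \rho$. For $\cG \in D^{b}_{\mathrm{coh}}(Y)$, the functor $\RG(Y, \cG)$ lies in $D^{b}(\IPAlg)$, and $\rho$ gives a perfect pairing
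\begin{equation} \label{eq:coh}
\RG(Y, \cG) \otimes^{L} \RG(Y, R\mathcal{H}om(\cG, \omega_{Y})) \to \Lambda_{\infty}[3-d].
\end{equation}
To see this, push forward to $Y_{0}$. There we may take $\cG = \OO_{Y_{0}}$, which generates $D^{b}_{\mathrm{coh}}(Y_{0})$. Its cohomology is built from $F[[x]]$ and the top local cohomology module. These are dual to each other, so (A2) applies.

\begin{Prop} \label{prop:PD}
The complexes $G_{i}$ on $Y$ are perfect, and they vanish unless $0 \le i \le m$. We have $G_{m} = \cL[-d]$ for a line bundle $\cL$, and the products $G_{i} \otimes^{L} G_{m-i} \to G_{m}$ are perfect pairings of $\OO_{Y}$-modules.
\end{Prop}

\begin{proof}
The $G_{i}$ are pseudo-coherent, so we may argue after derived base change to the residue field $k$ of a point $y \in Y$. Let $\mathcal{A}$ and $\mathcal{B}$ be the cohomology algebras of $G_{*} \otimes^{L} k$ and $\Omega_{*} \otimes^{L} k$. We must show that $\mathcal{A}$ is a Poincar\'e duality algebra with socle in degree $d$ and weight $m$. By (S3), there is a long exact sequence
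\[
\cdots \to \mathcal{A} \to \mathcal{B} \xrightarrow{\partial} \mathcal{B} \to \cdots
\]
of $\mathcal{A}$-modules, where $\partial$ preserves the degree and lowers the weight by $p$. In particular, the weight one part of $\mathcal{B}$ comes from $\mathcal{A}$. Note that $Y$ is a divisor in a regular scheme and that $\dim \OO_{Y,y} + \log_{p}[k : k^{p}] = d-1$.

Suppose that $Y$ is regular at $y$. Then $\mathcal{B}$ is an exterior algebra on $d-1$ generators of degree one and weight one. So $\partial = 0$, and $\mathcal{A}$ is an extension of the algebra $\mathcal{B}$ by the module $\mathcal{B}$, shifted in degree by one and in weight by $p$. The claim follows.

Otherwise, the fiber of the cotangent complex at $y$ has dimension $d$ in degree $0$ and dimension one in degree $-1$. Then $\mathcal{B}$ is the tensor product of an exterior algebra $\mathcal{E}$ on $d$ generators as above and a divided power algebra with basis $\gamma_{i}$ of degree zero and weight $i$. The weight one part generates the subalgebra $\mathcal{B}' = \mathcal{E}[\gamma_{1}]/(\gamma_{1}^{p})$, and $\mathcal{B} = \bigoplus_{l \ge 0} \mathcal{B}'\gamma_{pl}$. By (S5), $G_{i}$ has Tor-amplitude in degrees $\ge i-p+1$. So $\gamma_{pl}$ does not come from $\mathcal{A}$ when $l \ge 1$, and $\partial\gamma_{pl}$ is a non-zero multiple of $\gamma_{p(l-1)}$. As $\partial$ is $\mathcal{B}'$-linear, it is surjective with kernel $\mathcal{B}'$. Hence $\mathcal{A} = \mathcal{B}'$, and the claim follows again.
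\end{proof}

On a basic ring, $V_{r}$ carries two multiplicative filtrations (compare \cite[Section 3]{BM23}). The first is the image $\Fil^{i}V_{r}$ of the Nygaard filtration. It is decreasing, and by (S2) its graded pieces are the $G_{i}$, on which $B$ acts through Frobenius. The second is increasing and is given by the submodules $\theta^{(r-i)/p}C_{i}$ for $i \equiv r$ modulo $p$. We denote them simply by $C_{i}$. Its graded pieces are the $G_{i}$ with their usual $B$-module structure. Put
\[
M_{r} = V_{r} \oplus G_{r}, \qquad L^{1}_{r} = \Fil^{r}V_{r}, \qquad L^{2}_{r} = C_{r}.
\]
We embed $L^{1}_{*}$ and $L^{2}_{*}$ diagonally as graded subrings of $M_{*}$. Boldface letters denote the cohomology of these sheaves on $\hat{X}_{R}$, as functors in $R$.

Both filtrations become finite on taking cohomology over affine opens of $\hat{X}_{R}$. For the second this follows from Proposition \ref{prop:PD}. For the first, Proposition \ref{prop:PD} and the completeness in (S5) show that $V_{r} \to V_{r}/\Fil^{m+1}$ is an isomorphism on $\hat{X}$, and both sides commute with the base change to $R$. In particular, $\mathbf{L}^{1}_{m}$, $\mathbf{L}^{2}_{m}$ and $\mathbf{V}_{m}$ are described by
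\begin{equation} \label{eq:top}
\mathbf{L}^{1}_{m} \cong \mathbf{G}_{m}, \qquad \mathbf{L}^{2}_{m} \cong \mathbf{V}_{m}.
\end{equation}

\begin{Prop} \label{prop:square}
We have $\mathbf{K}_{*} \cong \mathbf{L}^{1}_{*} \times_{\mathbf{M}_{*}} \mathbf{L}^{2}_{*}$, and $\RG(X, \Lambda(*)) \to \mathbf{K}_{*}$ is a morphism of graded $E_{\infty}$-algebras. The objects $\mathbf{K}_{r}$ lie in $D^{b}(\IPAlg)$ and vanish unless $0 \le r \le m$.
\end{Prop}

\begin{proof}
On a basic ring, put $D^{i}_{r} = \cN^{\ge i}\Delta_{B}\{r\}/p$. The cone of $v_{1}$ is the derived equalizer of the two homomorphisms of graded rings
\[
\can, \varphi \colon D^{r}_{r}/v_{1}D^{r-p+1}_{r-p+1} \to V_{r}.
\]
The first factors through the quotient $D^{r}_{r}/v_{1}D^{r-p}_{r-p+1} = L^{1}_{r}$, and the second through the quotient $D^{r}_{r}/D^{r+1}_{r} = L^{2}_{r}$. The kernel of the first quotient map is carried isomorphically onto $\theta C_{r-p} \subset L^{2}_{r}$. So the source is $L^{1}_{r} \times_{G_{r}} L^{2}_{r}$, which gives the first assertion.

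The second follows from the two finite filtrations. Indeed, for $r<0$ we have $\mathbf{L}^{1}_{r} = \mathbf{M}_{r}$ and $\mathbf{L}^{2}_{r} = 0$, while for $r>m$ we have $\mathbf{L}^{1}_{r} = 0$ and $\mathbf{L}^{2}_{r} = \mathbf{M}_{r}$.
\end{proof}

\begin{Prop} \label{prop:v1duality}
Let $\tau' \colon \mathbf{K}_{m} \to \Lambda_{\infty}[2-2d]$ be a morphism that is non-zero on each connected component of $Y$. Then the pairings $\mathbf{K}_{r} \otimes^{L} \mathbf{K}_{m-r} \to \Lambda_{\infty}[2-2d]$ are perfect.
\end{Prop}

\begin{proof}
Everything decomposes over the components of $Y$, so we work on one of them. Put $T = \Lambda_{\infty}[3-2d]$ and $r' = m-r$. Composing $\tau'[1]$ with $\mathbf{M}_{m} \to \mathbf{K}_{m}[1]$ gives a morphism $(\tau_{V}, \tau_{G}) \colon \mathbf{M}_{m} \to T$, together with null-homotopies of its restrictions to $\mathbf{L}^{1}_{m}$ and $\mathbf{L}^{2}_{m}$.

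We first show that the pairings
\begin{equation} \label{eq:graded}
\mathbf{G}_{i} \otimes^{L} \mathbf{G}_{m-i} \to \mathbf{G}_{m} \xrightarrow{\tau_{G}} T
\end{equation}
are perfect. By \eqref{eq:coh}, we have $\tau_{G} = \rho \circ \ell$ for a unique homomorphism $\ell \colon \cL \to \omega_{Y}$. By Proposition \ref{prop:PD}, it suffices to show that $\ell$ is an isomorphism.

The isomorphisms \eqref{eq:top} hold locally on $Y$. The composite
\[
G_{m} \cong L^{1}_{m} \to V_{m} \cong L^{2}_{m} \to G_{m}
\]
is therefore a $p^{-1}$-linear endomorphism $\kappa'$ of $\cL$, and $\mathbf{K}_{m} \cong [\mathbf{G}_{m} \xrightarrow{\kappa'-1} \mathbf{G}_{m}]$. Hence $\tau_{G} \circ \kappa' = \tau_{G}$. By duality for Frobenius, we can write $\ell \circ \kappa' = \kappa \circ \ell'$ with $\ell'$ linear. Then $\rho \circ \ell' = \tau_{G} \circ \kappa' = \rho \circ \ell$, so $\ell' = \ell$. Locally, identify $\cL$ with $\omega_{Y}$ and write $\kappa' = \kappa \circ c$ for a function $c$. The relation $\ell \circ \kappa' = \kappa \circ \ell$ becomes
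\[
c\ell^{p} = \ell.
\]
So in each local ring, $\ell$ is zero or a unit. By connectedness, $\ell$ is zero or an isomorphism. If $\ell = 0$, then $\tau'$ factors through a morphism $\mathbf{G}_{m} \to T[-1]$. By \eqref{eq:coh}, this is an element of $H^{-1}(Y, \cL^{-1} \otimes \omega_{Y}) = 0$. This contradicts $\tau' \ne 0$, so \eqref{eq:graded} is perfect.

The ring $L^{a}_{*}$ acts on $M_{*}/L^{a}_{*}$ for $a = 1,2$. With the null-homotopies, this gives a morphism from the cartesian square defining $\mathbf{K}_{r}$ to the $T$-dual of the cocartesian square
\[
\begin{CD}
\mathbf{M}_{r'} @>>> \mathbf{M}_{r'}/\mathbf{L}^{1}_{r'} \\
@VVV @VVV \\
\mathbf{M}_{r'}/\mathbf{L}^{2}_{r'} @>>> \mathbf{K}_{r'}[1].
\end{CD}
\]
On $\mathbf{K}_{r}$ it is adjoint to the pairing in question. So it suffices to check perfectness at the other three vertices.

The inclusion $V_{r} \subset M_{r}$ identifies $M_{r}/L^{1}_{r}$ with $V_{r}/\Fil^{r+1}$ and $M_{r}/L^{2}_{r}$ with $V_{r}/C_{r-p}$. In both cases the summand $G_{r}$ goes, up to sign, to the graded piece $G_{r}$. The pairings at the vertices $\mathbf{L}^{1}_{r}$ and $\mathbf{L}^{2}_{r}$ thus come from the products
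\[
\Fil^{r}V_{r} \otimes V_{r'}/\Fil^{r'+1} \to V_{m}/\Fil^{m+1}, \qquad
C_{r} \otimes V_{r'}/C_{r'-p} \to V_{m}/C_{m-p}.
\]
The pairing at $\mathbf{M}_{r}$ is the sum of \eqref{eq:graded} for $i=r$ and a pairing that comes from $V_{r} \otimes V_{r'} \to V_{m}/C_{m-p}$. Filter the first of these three products by $\Fil$, and the other two by the $C_{i}$. The filtrations are finite, and the pairings on the graded pieces are \eqref{eq:graded} up to sign. So all three are perfect.
\end{proof}


\section{Isolated singularities} \label{sec:end}

In this section we prove Theorems \ref{thm:structure} and \ref{thm:duality} and the corollaries. By (S1) we have a distinguished triangle
\begin{equation} \label{eq:triangle}
\RG_{c}(A[1/p], \Lambda_{n}(r)) \to \RG(X, \Lambda_{n}(r)) \to \RG(\hat{X}, \Lambda_{n}(r)).
\end{equation}
The last term is an iterated extension of objects $\mathbf{K}_{s}$. So all three terms lie in $D^{b}(\IPAlg)$.

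\begin{Prop} \label{prop:trace}
The trace morphism of Section \ref{sec:constr} extends uniquely to a $\Lambda_{n}$-linear morphism $\tau \colon \RG(X, \Lambda_{n}(d)) \to \Lambda_{n}[1-2d]$.
\end{Prop}

\begin{proof}
Put $K = \RG(\hat{X}, \Lambda_{n}(d))$. We claim that $K(R)$ lies in degrees $\le 2d-2$ for every $R$. Compute it as the cohomology of a complex of Zariski sheaves on $Y$, which has dimension $d-2$. By (S4), this complex lies in degrees $\le d+1$. The regular locus of $Y_{\mathrm{red}}$ and its base change to $R$ have no non-zero $d$-forms. So the cohomology sheaf in degree $d+1$ is supported in dimension $\le d-3$. The claim follows.

By \eqref{eq:triangle}, an extension is therefore unique, and the obstruction to its existence is a homomorphism $f \colon H^{2d-2}K \to \Lambda_{n}$. If $f \ne 0$, there is a class $\xi \in H^{2d-2}(K(\overline{F}))$ with $f(\xi) \ne 0$. Choose a perfect field $F' \supset \overline{F}$ with a class $\chi \in H^{1}(F', \Lambda_{n})$ of order $p^{n}$. Then $f(\chi \cup \xi) = \pm f(\xi)\chi \ne 0$. But $\chi \cup \xi$ lies in $H^{2d-1}(K(F')) = 0$. Hence $f=0$.
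\end{proof}

\begin{Prop} \label{prop:perfect}
The pairing
\[
\RG(X, \Lambda_{n}(r)) \otimes^{L} \RG(X, \Lambda_{n}(d-r)) \to \Lambda_{\infty}[1-2d]
\]
defined by $\tau$ is perfect.
\end{Prop}

\begin{proof}
By d\'evissage we may assume that $n=1$. Put $\mathbf{A}_{r} = \RG(X, \Lambda(r))$. We have $\mathbf{A}_{r} = \RG_{c}(A[1/p], \Lambda(r))$ for $r<0$. By (S2) and Proposition \ref{prop:square}, we have $\mathbf{A}_{r} = \RG(A[1/p], \Lambda(r))$ for $r>d$. So the case $r<0$ is Theorem \ref{thm:generic} (2).

Let $\partial \colon \mathbf{K}_{r} \to \mathbf{A}_{r-p+1}[1]$ be the connecting morphism, and put $\tau' = \tau \circ \partial$ on $\mathbf{K}_{m}$. We check that $\tau'$ is non-zero on each component of $Y$. There are distinguished triangles
\[
\RG_{c}(A[1/p], \Lambda(r)) \to \RG(A[1/p], \Lambda(r)) \to \mathbf{B}_{r},
\]
where $\mathbf{B}_{r}(R) = R\Gamma(Y_{R}, i^{*}Rj_{*}\Lambda(r))$. By Theorem \ref{thm:generic} (2) and the five lemma, the connecting morphism followed by $\tau$ gives a perfect pairing between $\mathbf{B}_{0}$ and $\mathbf{B}_{d}$. The idempotent of a component of $Y$ is a non-zero section of $\mathbf{B}_{0}$. So $\mathbf{B}_{d} \to \Lambda_{\infty}[2-2d]$ is non-zero on each component. The triangle for $r=d$ maps to $\mathbf{A}_{d} \to \mathbf{A}_{m} \to \mathbf{K}_{m}$, so this morphism factors through $\tau'$. Thus Proposition \ref{prop:v1duality} applies to $\tau'$.

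Since $\partial$ is $\mathbf{A}_{*}$-linear, the pairings give a morphism of distinguished triangles, up to sign,
\[
\begin{CD}
\mathbf{A}_{r-p+1} @>{v_{1}}>> \mathbf{A}_{r} @>>> \mathbf{K}_{r} \\
@VVV @VVV @VVV \\
\mathbf{A}_{m-r}^{\vee}[1-2d] @>>> \mathbf{A}_{d-r}^{\vee}[1-2d] @>>> \mathbf{K}_{m-r}^{\vee}[2-2d].
\end{CD}
\]
The right vertical morphism is an isomorphism. By induction on $r$, so are the others. Exchanging $r$ and $d-r$ gives the other adjoint.
\end{proof}

\begin{Prop} \label{prop:ranges}
The group $\bH^{q}(X, \Lambda_{n}(r))$ is ind-algebraic for $q>r$ and pro-algebraic for $q<r+d$. It lies in $\WF$ for all $q$.
\end{Prop}

\begin{proof}
Put $K = \RG(X, \Lambda_{n}(r))$. Consider the distinguished triangle of functors $P \to K \to Q$ with
\[
P(R) = R\Gamma(A_{R}, \Lambda_{n}(r)), \qquad Q(R) = R\Gamma_{\m}(A_{R}, \Lambda_{n}(r))[1].
\]
By Proposition \ref{prop:synW}, each $H^{q}P$ is a pro-algebraic group in $\WF$. It vanishes for $q>r$ by (S4), applied to $A_{R} \to R$. By (S1) and \eqref{eq:trunc}, $Q$ is a finite iterated extension of $\RG_{c}(A[1/p], \Lambda_{n}(r))$ and of shifts of the functors $R \mapsto R\Gamma_{\m}(A, C_{i}) \otimes_{F} R$. So each $H^{q}Q$ is ind-algebraic. This proves that $H^{q}K$ is ind-algebraic for $q>r$.

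Now consider the triangle
\[
(\tau_{>r}K)^{\vee} \to K^{\vee} \to (\tau_{\le r}K)^{\vee}.
\]
The first term is pro-algebraic by (A1). The third lies in degrees $\ge -r$, and its cohomology in degree $-r$ is $\sHom(H^{r}K, \Lambda_{\infty})$. This sheaf is pro-algebraic, by the exact sequence
\[
H^{r-1}Q \to H^{r}P \to H^{r}K \to H^{r}Q \to 0,
\]
(A1) and the finiteness of $\pi_{0}H^{r}P$. So $H^{k}(K^{\vee})$ is pro-algebraic for $k \le -r$. By Proposition \ref{prop:perfect}, this says that $\bH^{q}(X, \Lambda_{n}(d-r))$ is pro-algebraic for $q<(d-r)+d$. As $r$ was arbitrary, the first assertion is proved.

Let $q<r+d$. The image of $H^{q}P \to H^{q}K$ lies in $\WF$ by (A3). The cokernel is pro-algebraic and embeds in $H^{q}Q$, so it is algebraic. Hence $H^{q}K \in \WF$.

Finally, let $q>r$, and put $K' = \RG(X, \Lambda_{n}(d-r))$, so that $K \cong K'^{\vee}[1-2d]$. The complex $\tau_{\ge 2d-r}K'$ is ind-algebraic. By (A1), $(\tau_{\ge 2d-r}K')^{\vee}[1-2d]$ lies in degrees $\le r$. Hence $H^{q}K$ is a cohomology group of $(\tau_{<2d-r}K')^{\vee}$. The cohomology groups of $\tau_{<2d-r}K'$ lie in $\WF$ by the previous paragraph. So $H^{q}K \in \WF$ by (A4).
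\end{proof}

Theorem \ref{thm:duality} follows from Propositions \ref{prop:perfect} and \ref{prop:ranges} and (A4). For Theorem \ref{thm:structure}, only the vanishing remains. The groups vanish for $q<0$ because $X_{R}$ is $p$-quasisyntomic. The group $\bH^{0}(X, \Lambda_{n}(r))$ lies in $\WF$ and has finitely many $\overline{F}$-points by (S5), so it is finite. By duality, the groups vanish for $q>2d-1$. This proves Theorem \ref{thm:structure}.

\begin{proof}[Proof of Corollary \ref{cor:cft}]
For (1), take the $F$-points of the connected-\'etale sequence of $\bH^{1}(U, \Lambda_{n})$, and apply Theorem \ref{thm:generic} and (A4).

For (2), the maximal pro-nilpotent quotient of $\pi_{1}(X)$ is topologically finitely generated by \cite{Suz23}. So $\bH^{1}(X, \Lambda_{n})$ is finite. By Theorem \ref{thm:duality}, it is dual to $\pi_{0}\bH^{2d-2}(X, \Lambda_{n}(d))$. The same theorem shows that $\bH^{2d-1}(X, \Lambda_{n}(d))$ has trivial identity component and is dual to $H^{0}(X, \Lambda_{n}) = \Lambda_{n}$.
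\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
Let $K$ be a bounded complex with cohomology in $\WF$. By \cite[Section 12]{Suz22}, the groups $H^{q}(K(F))$ are locally compact and Pontryagin dual to $H^{1-q}(K^{\vee}(F))$. They fit in exact sequences
\[
0 \to H^{1}(F, \pi_{0}H^{q-1}K) \to H^{q}(K(F)) \to (H^{q}K)(F) \to 0
\]
with finite first term. Apply this to Theorems \ref{thm:structure} and \ref{thm:duality}. The last assertion is the case $q=2$, $r=1$, by the Kummer sequence.
\end{proof}


\end{document}
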